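\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,mathtools}
\usepackage[margin=27mm]{geometry}
\usepackage{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{problem}{Problem}
\numberwithin{equation}{section}
\newcommand{\E}{\mathbb E}
\newcommand{\K}{\mathbb K}
\newcommand{\1}{\mathbf 1}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pt}{\mathbin{\widehat\otimes_\pi}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\title[Compact approximation properties of duals]{Compact approximation properties of Banach spaces and their duals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We construct a Banach space $Y$ which fails the compact approximation property (CAP), although $Y^*,Y^{**},\ldots$ are all separable and have the metric CAP. This gives a negative answer to the duality problem for the CAP, Problem~8.5 in Casazza's survey of approximation properties. We also construct a separable dual space which has the CAP and fails the bounded CAP. Thus neither of Grothendieck's two theorems on the approximation property of dual spaces extends to compact operators. Finally, we determine which sets of integers $m\ge0$ occur as the set of orders for which the $m$th dual of a Banach space fails the CAP. All the examples come from one operator on a subspace of $L_4$ and a tensor of trace one built from random orthogonal matrices.
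\end{abstract}
\maketitle

\section{Introduction}
The scalar field $\K$ is $\mathbb R$ or $\mathbb C$, and operators are bounded and linear. An operator is \emph{approximable} if it is a norm limit of finite-rank operators. We write $X^{(m)}$ for the $m$th dual of a Banach space $X$, with $X^{(0)}=X$. The space $X$ has the compact approximation property (CAP) if to each compact $K\subset X$ and each $\varepsilon>0$ there corresponds a compact operator $S$ on $X$ with
\[
 \sup_{x\in K}\|Sx-x\|<\varepsilon .
\]
Adding the requirement $\|S\|\le\lambda$ defines the $\lambda$-bounded CAP ($\lambda$-BCAP). We speak of the BCAP when this holds for some $\lambda$, and of the metric CAP (MCAP) when it holds for $\lambda=1$. With finite-rank operators in place of compact ones, these definitions give the classical AP, BAP and MAP. Each of the CAP and the BCAP is an isomorphic invariant and passes to complemented subspaces. An $\ell_2$ sum has the CAP exactly when all its summands do.

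Grothendieck \cite{G} proved two basic theorems about dual spaces. The AP passes from $X^*$ to $X$, and a separable dual with the AP has the MAP; see \cite[Section~1.e]{LT}. Both proofs use the fact that a finite-rank operator on $X^*$ can be approximated, uniformly on compact sets, by adjoints of finite-rank operators on $X$.

In 1992, Willis \cite{Wil} showed that the CAP is strictly weaker than the AP, even for reflexive spaces. Gr{\o}nb{\ae}k and Willis \cite{GW} then showed that compact approximations of the identity on a dual space cannot always be chosen to be adjoints. In 1996, Casazza and Jarchow \cite{CJ} constructed a space which fails the BCAP although all its duals have the MCAP. Since a space without the BCAP may still have the CAP, their result left open the compact version of the first theorem of Grothendieck.

\begin{problem}[{\cite[Problem~8.5]{Cas}}]\label{prob:dual}
If $X^*$ has the CAP, must $X$ have the CAP?
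\end{problem}

The answer is positive for reflexive spaces. Choi and Kim \cite{CK} obtained a positive answer under a weak$^*$ density assumption on the adjoints among the compact operators on $X^*$.

The second theorem of Grothendieck also has partial extensions. Cho and Johnson \cite{ChJ} proved that the CAP implies the MCAP for reflexive spaces. Godefroy and Saphar \cite{GS88} proved the same for a separable dual, provided that the approximating operators are adjoints. It remained to decide whether this proviso is needed; see \cite[Section~8]{Cas} for background.

\begin{problem}\label{prob:metric}
If $X^*$ is separable and has the CAP, must it have the MCAP, or at least the BCAP?
\end{problem}

Ma \cite{Ma}, starting from a renorming theorem for $\ell_1$ due to OpenAI, recently gave a dual space with the AP and without the BAP. By Grothendieck's theorem such a dual is never separable, so examples of this kind do not decide Problem~\ref{prob:metric}.

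We answer both questions in the negative. The first theorem replaces the BCAP by the CAP in the result of Casazza and Jarchow.

\begin{theorem}\label{thm:dual}
There is a Banach space $Y$ which fails the CAP, while $Y^{(m)}$ is separable and has the MCAP for every $m\ge1$.
\end{theorem}

In the second theorem the space without the CAP is itself a dual. Recall that a finite-dimensional decomposition (FDD) is \emph{shrinking} if the adjoints of its partial sum projections converge pointwise to the identity.

\begin{theorem}\label{thm:bidual}
There is a Banach space $Z$ with a shrinking FDD such that $X=Z^{**}$ has the following properties.
\begin{enumerate}
\item All the spaces $X^{(m)}$ are separable, and $X/Z$ is isomorphic to a subspace of $L_4$ with the MCAP.
\item $X^{(m)}$ fails the CAP for even $m\ge0$ and has the BCAP for odd $m$.
\item There is no equivalent norm on $X$ whose dual has the MCAP.
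\end{enumerate}
\end{theorem}

The space $X^*$ answers the metric part of Problem~\ref{prob:metric}. The pair $(X,Z)$ also shows that a three-space theorem of Godefroy and Saphar \cite{GS89} has no compact version. That theorem says that the AP and the BAP each pass from $X/Z$ to $X$ when $Z$ has the BAP and $Z^\perp$ is complemented in $X^*$. Our pair meets both conditions.

A sum of renormings of $X$ answers the remaining part of Problem~\ref{prob:metric}.

\begin{corollary}\label{cor:unbounded}
There is a separable dual space which has the CAP and fails the BCAP. All its duals can be taken to be separable.
\end{corollary}

Every dual space is complemented in its bidual. Hence the CAP passes from $U^{(m+2)}$ to $U^{(m)}$ for every Banach space $U$ and every $m\ge1$. The two theorems together show that there is no other general relation between the CAP of different duals.

\begin{corollary}\label{cor:pattern}
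For a set $\Sigma\subseteq\{0,1,2,\ldots\}$ the following conditions are equivalent.
\begin{enumerate}
\item If $m\in\Sigma$ and $m\ge1$, then $m+2\in\Sigma$.
\item There is a Banach space $U$ such that $U^{(m)}$ fails the CAP exactly for $m\in\Sigma$.
\end{enumerate}
In \textup{(2)} all the spaces $U^{(m)}$ can be taken to be separable.
\end{corollary}

Our starting point is the method by which Cai and Sun \cite[Section~3]{CS} disprove the AP for a pair consisting of a space and a subspace. They join successive finite-dimensional blocks by random orthogonal matrices. This produces a tensor of trace one which annihilates every finite-rank operator preserving the subspace. We use their random frames and their fourth moment estimate. The comparison of normalized traces on successive blocks goes back to Enflo \cite{Enf} and Davie \cite{Dav}.

Following Willis \cite{Wil}, we let the weights of the blocks depend on a continuous parameter. The resulting space $W$ of vector-valued functions has the MCAP. On $W$ we consider the operator $R$ given by the identity minus Hardy's averaging operator. The main new step is a tensor which separates the inclusion $\ker R\to W$ from every compact $T:\ker R\to W$ for which $RT$ is approximable.

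We then build spaces on which every compact operator induces such a $T$. For Theorem~\ref{thm:dual} we couple $R$ with the quotient map of a James--Lindenstrauss space \cite{Jam,Lin}. These spaces were already combined with Willis's example in \cite{CJ}. For Theorem~\ref{thm:bidual} we modify the $J$-sum of Bellenot \cite{Bel} so that $\ker R$ lifts to the bidual. In both cases the dual is isomorphic to the sum of $W^*$ and a space with an FDD.

Section~\ref{sec:trace} contains the trace criteria. The space $W$, the operator $R$ and the tensor are constructed in Section~\ref{sec:core}. Theorem~\ref{thm:dual} is proved in Section~\ref{sec:graph} and Theorem~\ref{thm:bidual} in Section~\ref{sec:james}. The two corollaries are deduced in Section~\ref{sec:cor}.

\section{Trace criteria for compact approximation}\label{sec:trace}
Let $E$ and $W$ be Banach spaces. Every element of the projective tensor product $E\pt W^*$ can be written as
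\begin{equation}\label{eq:rep}
 u=\sum_i x_i\otimes g_i,\qquad \|x_i\|\to0,\qquad \sum_i\|g_i\|<\infty .
\end{equation}
For an operator $T:E\to W$ put $\pr Tu=\sum_i g_i(Tx_i)$. This number does not depend on the representation, and $|\pr Tu|\le\|T\|\,\|u\|_\pi$. The functionals $T\mapsto\pr Tu$ are exactly the linear functionals which are continuous for uniform convergence on compact sets \cite[Proposition~1.e.3]{LT}. When $E=W$ we write $\tr u=\pr{I_W}u$.

Now let $R$ be an operator on $W$, let $E=\ker R$, and let $\iota:E\to W$ be the inclusion. We call $u\in E\pt W^*$ a \emph{test tensor for $R$} if $\pr\iota u=1$ and
\begin{equation}\label{eq:test}
 \pr Tu=0\quad\text{whenever $T:E\to W$ is compact and $RT:E\to W$ is approximable.}
\end{equation}
Condition \eqref{eq:test} applies in particular to restrictions of compact operators on $W$ which preserve $E$. So a test tensor expresses a strong failure of the CAP for the pair $(W,E)$. The next lemma transfers this failure to a single space.

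\begin{lemma}\label{lem:criterion}
Suppose that $R$ has a test tensor. Let $X$ be a Banach space, and let $j:E\to X$ and $q:X\to W$ be operators with $qj=\iota$. If $Rq$ is the pointwise limit of a sequence of finite-rank operators from $X$ to $W$, then $X$ fails the CAP.
\end{lemma}
\begin{proof}
Let $V_n\to Rq$ be such a sequence. It is bounded, so it converges uniformly on compact sets. If $S$ is a compact operator on $X$, then $V_nSj\to RqSj$ in norm. Thus \eqref{eq:test} applies to $T=qSj$. Represent the test tensor as in \eqref{eq:rep}, and let $K$ be the compact set $\{0\}\cup\{jx_i\}_i$. Then
\[
 1=\pr{q(I-S)j}{u}\le\|q\|\Big(\sum_i\|g_i\|\Big)\sup_{x\in K}\|x-Sx\| .
\]
The set $K$ and the constant do not depend on $S$.
\end{proof}

In the positive direction we need a case of the theorem of Godefroy and Saphar \cite{GS88} mentioned above. We include the short argument. Note that the hypothesis is invariant under isomorphisms.

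\begin{lemma}\label{lem:metric}
Let $G^*$ be separable. Suppose that there are compact operators $T_n$ on $G$ such that $T_n^*\to I$ pointwise on $G^*$. Then $G$ and $G^*$ have the MCAP.
\end{lemma}
\begin{proof}
Each $v\in G^*\pt G^{**}$ defines a functional $\Phi_v(T)=\pr{T^*}v$ on the space $\mathcal K(G)$ of compact operators. The separable dual $G^*$ has the Radon--Nikod\'ym property. By Feder and Saphar \cite[Theorem~1]{FS}, it follows that $v\mapsto\Phi_v$ is a metric quotient map onto $\mathcal K(G)^*$. The number $\tr v=\lim_n\Phi_v(T_n)$ depends only on $\Phi_v$, and $|\tr v|\le\|v\|_\pi$. Therefore
\[
 |\tr v|\le\|\Phi_v\|=\sup\{|\pr{T^*}v|:T\in\mathcal K(G),\ \|T\|\le1\}.
\]
By the Hahn--Banach theorem, $I_{G^*}$ lies in the closure of these operators $T^*$ for uniform convergence on compact sets. Applying the same inequality to the transposes of elements of $G\pt G^*$ gives the MCAP of $G$.
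\end{proof}

\section{An operator on a subspace of \texorpdfstring{$L_4$}{L4}}\label{sec:core}
All our examples rest on the following statement.

\begin{proposition}\label{prop:core}
There are a closed subspace $W$ of $L_4(0,1)$ and an operator $R$ on $W$ with the following properties.
\begin{enumerate}
\item A sequence of compact contractions on $W$ converges pointwise to the identity.
\item The operator $R$ has a test tensor.
\end{enumerate}
\end{proposition}

By (1) and Lemma~\ref{lem:metric} with $G=W^*$, both $W$ and $W^*$ have the MCAP.

\subsection{Random frames and fourth moments}
Block indices run over the integers $k\ge3$. Put $n_k=2^k$ and $m_k=n_k+n_{k+1}=3n_k$. Let $H_k=\K^{n_k}$, with unit vector basis $(e_{k,i})_i$. On $\K^m$ we use the Euclidean norm $|\cdot|_2$ and the norm
\[
 |x|=\Big(m\sum_{j=1}^m|x_j|^4\Big)^{1/4}.
\]
They satisfy
\begin{equation}\label{eq:norms}
 |x|_2\le|x|\le m^{1/4}|x|_2,\qquad |x_j|\le m^{-1/4}|x| .
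\end{equation}
Let $O_k=(A_k\ B_k)$ be independent Haar-distributed real orthogonal matrices of order $m_k$, where $A_k$ has $n_k$ columns and $B_k$ has $n_{k+1}$ columns. For $h=(h_k)\in\prod_kH_k$ define
\[
 (\Gamma h)_k=A_kh_k+B_kh_{k+1}\in\K^{m_k},\qquad
 [h]=\Big(\sum_k|(\Gamma h)_k|^4\Big)^{1/4}.
\]
We regard $H_k$ and $H_k\oplus H_{k+1}$ as subspaces of the product. Let $(\varepsilon_j)$ be the unit vector basis of $\K^{m_k}$ and set
\[
 D_k=\operatorname{diag}\big(I_{n_k},-\tfrac12I_{n_{k+1}}\big),\qquad
 v_{k,j}=D_kO_k^\top\varepsilon_j\in H_k\oplus H_{k+1}.
\]
The matrix $D_k$ has trace zero. The proof of the next lemma follows the moment calculations in \cite[Section~3]{CS}.

\begin{lemma}\label{lem:moments}
For all $k,i,j$ we have $\E[e_{k,i}]\le2$ and $\E[v_{k,j}]\le3$.
\end{lemma}
\begin{proof}
If $\theta$ is uniform on the Euclidean unit sphere of $\mathbb R^m$, then $\E\theta_j^4=3/(m(m+2))$, and so $\E|\theta|^4\le3$. The sequence $\Gamma e_{k,i}$ has at most two nonzero blocks, and each is uniform on a unit sphere. Hence $\E[e_{k,i}]^4\le6$.

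The sequence $\Gamma v_{k,j}$ is supported on the blocks $k-1,k,k+1$, the first being absent if $k=3$. The vector $v_{k,j}$ depends only on $O_k$ and has Euclidean norm at most one. Conditioning on $O_k$ shows that each of the blocks $k\pm1$ contributes at most $3$ to $\E[v_{k,j}]^4$.

The block $k$ equals $\Lambda\varepsilon_j$, where $\Lambda=O_kD_kO_k^\top$. Write $m=m_k$, and let $\lambda_1,\ldots,\lambda_m$ be the diagonal entries of $D_k$. For a real Euclidean unit vector $y$, the variable $y^\top\Lambda y$ is distributed as $\sum_i\lambda_i\theta_i^2$. Let $\gamma=|\gamma|_2\theta$ be a standard Gaussian vector, so that $|\gamma|_2$ and $\theta$ are independent. We have $\sum_i\lambda_i=0$, $|\lambda_i|\le1$, $\E(\gamma_i^2-1)^2=2$ and $\E(\gamma_i^2-1)^4=60$. Thus
\[
 \E|\gamma|_2^8\cdot\E(y^\top\Lambda y)^4
 =\E\Big(\sum_i\lambda_i(\gamma_i^2-1)\Big)^4\le60m+12m^2\le72m^2 .
\]
Since $\E|\gamma|_2^8\ge m^4$, we get $\E(y^\top\Lambda y)^4\le72m^{-2}$. An off-diagonal entry $\Lambda_{lj}$ is half the difference of the values of this quadratic form at $(\varepsilon_l\pm\varepsilon_j)/\sqrt2$. So every entry satisfies $\E\Lambda_{lj}^4\le72m^{-2}$, and $\E|\Lambda\varepsilon_j|^4\le72$. Altogether $\E[v_{k,j}]^4\le78<3^4$.
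\end{proof}

Put
\[
 \alpha_k=\frac1{n_k}\sum_{i=1}^{n_k}[e_{k,i}],\qquad
 \beta_k=\frac{m_k^{-1/4}}{n_k}\sum_{j=1}^{m_k}[v_{k,j}].
\]
Lemma~\ref{lem:moments} gives $\E\alpha_k\le2$ and $\E\beta_k\le9m_k^{-1/4}$. By Fatou's lemma and Tonelli's theorem, almost surely
\begin{equation}\label{eq:choice}
 \liminf_k\alpha_k<\infty,\qquad \sum_kk^2\beta_k<\infty .
\end{equation}
From now on the matrices $O_k$ are fixed so that \eqref{eq:choice} holds.

\subsection{Compact averages and the operator \texorpdfstring{$R$}{R}}
Let $\mu_k$ be the measure $k^{-t}\,dt$ on $(0,1)$. Its total mass is at most $1/\log k$, which is less than one. Let $\mathcal L$ be the space of sequences of measurable functions $x_k:(0,1)\to\K^{m_k}$ for which
\[
 \|x\|^4=\sum_k\|x_k\|_k^4<\infty,\qquad\text{where}\quad
 \|x_k\|_k^4=\int_0^1|x_k(t)|^4\,d\mu_k(t).
\]
This is the $L_4$ space of a separable nonatomic measure, so it is isometric to $L_4(0,1)$. Define
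\[
 W=\{f=(f_k): f_k\in L_4(0,1;H_k),\ \Gamma f\in\mathcal L\},\qquad \|f\|=\|\Gamma f\|,
\]
where $\Gamma$ is applied for each $t$. Orthogonality of $O_k$ gives $f_k=A_k^\top(\Gamma f)_k$. It also shows that $\Gamma$ maps $W$ isometrically onto the closed subspace
\[
 \{x\in\mathcal L: B_k^\top x_k=A_{k+1}^\top x_{k+1}\text{ for all }k\}.
\]
In particular, $W$ is separable and reflexive.

Suppose that an operator on scalar functions has norm at most $c$ on every $L_4(\mu_k)$. Acting on each scalar coordinate, it defines an operator of norm at most $c$ on $\mathcal L$. This action commutes with $\Gamma$, so it also defines an operator of norm at most $c$ on $W$. We apply this remark twice.

First extend functions by zero to $t\le0$ and put
\[
 C_\delta f(t)=\frac1\delta\int_\delta^{2\delta}f(t-s)\,ds\qquad(\delta>0).
\]
Translation to the right by $s$ has norm at most $k^{-s/4}$ on $L_4(\mu_k)$. So $C_\delta$ has norm at most $k^{-\delta/4}$ on the $k$th block of $\mathcal L$. It is compact on that block, since it is an integral operator with bounded kernel acting on finitely many coordinates. As $k^{-\delta/4}\to0$, the operator $C_\delta$ is a compact contraction on $\mathcal L$, and hence on $W$. Continuity of translations gives $C_\delta\to I$ pointwise on each block as $\delta\to0$. The same then holds on $\mathcal L$ and on $W$. This proves Proposition~\ref{prop:core}(1).

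Next put
\[
 Mf(t)=\frac1t\int_0^tf(s)\,ds,\qquad R=I-M .
\]
The weight $\omega(t)=k^{-t/4}$ is decreasing, so $\omega|Mf|\le M(\omega|f|)$. By Hardy's inequality, $M$ has norm at most $4/3$ on every $L_4(\mu_k)$. Thus $R$ is an operator on $W$. For a scalar function $f\in L_4(0,1)$ we have $(Mf)'(t)=Rf(t)/t$ almost everywhere, and $Mf$ is absolutely continuous on $[s,1]$ for $s>0$. Therefore
\begin{equation}\label{eq:hardy}
 \int_0^1f(t)\,dt-\frac1s\int_0^sf(t)\,dt=\int_s^1Rf(t)\,\frac{dt}t\qquad(0<s<1).
\end{equation}

Let $E=\ker R\subset W$. We identify a finitely supported $h\in\prod_kH_k$ with the corresponding constant function. Then $h\in E$, and the bound on the mass of $\mu_k$ gives
\begin{equation}\label{eq:constants}
 \|h\|\le[h],\qquad \|e_{k,i}\|\le(\log(k-1))^{-1/4}[e_{k,i}]\quad(k\ge4).
\end{equation}

\subsection{A tensor of trace one}
For $\varphi\in L_\infty(0,1)$ define functionals on $W$ by
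\[
 a_{k,i}^\varphi(f)=\int_0^1\varphi(t)f_{k,i}(t)\,dt,\qquad
 b_{k,j}^\varphi(f)=\int_0^1\varphi(t)(\Gamma f)_{k,j}(t)\,dt ,
\]
and put
\[
 \kappa_k(\varphi)=\Big(\int_0^1|\varphi(t)|^{4/3}k^{t/3}\,dt\Big)^{3/4}\le k^{1/4}\|\varphi\|_\infty .
\]
Since $|f_k(t)|_2\le|(\Gamma f)_k(t)|_2$, H\"older's inequality and \eqref{eq:norms} give
\begin{equation}\label{eq:functionals}
 \Big(\sum_i|a_{k,i}^\varphi(f)|^2\Big)^{1/2}\le\kappa_k(\varphi)\,\|(\Gamma f)_k\|_k,\qquad
 \|b_{k,j}^\varphi\|\le m_k^{-1/4}\kappa_k(\varphi).
\end{equation}
Consider the finite tensors
\[
 u_k(\varphi)=\frac1{n_k}\sum_{i=1}^{n_k}e_{k,i}\otimes a_{k,i}^\varphi\in E\otimes W^* .
\]

\begin{lemma}\label{lem:limit}
The tensors $u_k(\varphi)$ converge in $E\pt W^*$ to a tensor $u(\varphi)$, and
\begin{equation}\label{eq:tail}
 \|u(\varphi)-u_k(\varphi)\|_\pi\le\|\varphi\|_\infty\sum_{l\ge k}l^{1/4}\beta_l .
\end{equation}
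Moreover, $\pr\iota{u(\varphi)}=\int_0^1\varphi$, and $\pr T{u(\varphi)}=0$ for every approximable $T:E\to W$.
\end{lemma}
\begin{proof}
We claim that
\[
 u_k(\varphi)-u_{k+1}(\varphi)=\frac1{n_k}\sum_{j=1}^{m_k}v_{k,j}\otimes b_{k,j}^\varphi .
\]
A finite tensor is determined by the associated operator from $W$ to $E$. Fix $f\in W$ and put $h_l=\int_0^1\varphi f_l\in H_l$. The left side sends $f$ to $n_k^{-1}D_k(h_k,h_{k+1})$. The right side sends it to $n_k^{-1}D_kO_k^\top O_k(h_k,h_{k+1})$, which proves the claim. By \eqref{eq:constants} and \eqref{eq:functionals}, the difference has projective norm at most $\beta_k\kappa_k(\varphi)$. Convergence and \eqref{eq:tail} now follow from \eqref{eq:choice}.

Since $a_{k,i}^\varphi(e_{k,i})=\int_0^1\varphi$, we have $\pr\iota{u_k(\varphi)}=\int_0^1\varphi$ for every $k$.

For the last assertion it suffices to consider $Tx=x^*(x)f$, with $x^*\in E^*$ and $f\in W$. In the notation above, $\pr T{u_k(\varphi)}=n_k^{-1}x^*(h_k)$. The sequence $\Gamma h_k$ has at most two nonzero blocks, each of Euclidean norm $|h_k|_2$. Thus \eqref{eq:norms} and \eqref{eq:functionals} give
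\[
 \|h_k\|\le2m_k^{1/4}|h_k|_2\le2m_k^{1/4}k^{1/4}\|\varphi\|_\infty\|f\| .
\]
This is $o(n_k)$, so $\pr T{u(\varphi)}=0$.
\end{proof}

We show that $u(\1)$ is a test tensor. When $RT$ is approximable, identity \eqref{eq:hardy} lets us move the mass of $\varphi$ towards $t=0$ without changing $\pr T{u(\varphi)}$. Near $t=0$ the vectors and functionals in $u_k(\varphi)$ have reciprocal sizes, and compactness of $T$ can be used.

\begin{proof}[Proof of Proposition~\ref{prop:core}\textup{(2)}]
By Lemma~\ref{lem:limit}, $\pr\iota{u(\1)}=1$. Let $T:E\to W$ be compact with $RT$ approximable. Put $s_k=1/\log k$ and define the bounded functions
\[
 \varphi_k=s_k^{-1}\1_{(0,s_k)},\qquad \psi_k(t)=t^{-1}\1_{(s_k,1)}(t).
\]
By \eqref{eq:hardy}, $a_{l,i}^{\1}-a_{l,i}^{\varphi_k}=R^*a_{l,i}^{\psi_k}$ for all $l$ and $i$. Evaluate at $Te_{l,i}$, average over $i$, and let $l\to\infty$ with $k$ fixed. Lemma~\ref{lem:limit} gives
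\begin{equation}\label{eq:move}
 \pr T{u(\1)}-\pr T{u(\varphi_k)}=\pr{RT}{u(\psi_k)}=0 .
\end{equation}

Since $T$ is compact, the numbers
\[
 \eta_k=\sup\{\|(\Gamma Tx)_k\|_k:x\in E,\ \|x\|\le1\}
\]
tend to zero. On $(0,s_k)$ we have $k^t\le3$, and so $\kappa_k(\varphi_k)\le(3\log k)^{1/4}$. For $k\ge4$, \eqref{eq:functionals} and \eqref{eq:constants} yield
\[
 |\pr T{u_k(\varphi_k)}|
 \le\kappa_k(\varphi_k)\,\eta_k\,\frac1{n_k}\sum_i\|e_{k,i}\|
 \le\Big(\frac{3\log k}{\log(k-1)}\Big)^{1/4}\eta_k\alpha_k\le2\eta_k\alpha_k .
\]
Combine this with \eqref{eq:move} and \eqref{eq:tail}, using $\|\varphi_k\|_\infty=\log k$. For every $k\ge4$ we obtain
\[
 |\pr T{u(\1)}|\le2\eta_k\alpha_k+\|T\|\sum_{l\ge k}l^2\beta_l .
\]
By \eqref{eq:choice}, the lower limit of the right side is zero.
\end{proof}

In the rest of the paper, $W$, $R$ and $E=\ker R$ are the objects just constructed.

\section{A space without the CAP whose duals have the MCAP}\label{sec:graph}
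We use the following theorem of Lindenstrauss, which extends a construction of James \cite{Jam}.

\begin{theorem}[{\cite{Lin}}]\label{thm:lind}
For every separable Banach space $U$ there are a Banach space $N$ with a shrinking basis and a surjective operator $Q:N^*\to U$ such that $N^{**}=N\oplus Q^*(U^*)$.
\end{theorem}

\begin{proof}[Proof of Theorem~\ref{thm:dual}]
Apply Theorem~\ref{thm:lind} to $U=W$, and let $P_n$ be the basis projections of $N$. Set
\[
 Y=\{(w,l)\in W\oplus_2N^*:Rw=Ql\}.
\]
Define $j:E\to Y$ by $jx=(x,0)$ and $q:Y\to W$ by $q(w,l)=w$. Then $qj=\iota$. Since the basis is shrinking,
\[
 Rq(w,l)=Ql=\lim_nQP_n^*l\qquad((w,l)\in Y).
\]
By Lemma~\ref{lem:criterion}, $Y$ fails the CAP.

The space $Y$ is the kernel of the surjection $\Theta(w,l)=Rw-Ql$ onto $W$. Its annihilator in $W^*\oplus N^{**}$ therefore consists of the vectors $\Theta^*h=(R^*h,-Q^*h)$ with $h\in W^*$. For $g,h\in W^*$ and $z\in N$,
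\[
 (g,z+Q^*h)=(g+R^*h,z)-\Theta^*h .
\]
Also, $\Theta^*h\in W^*\oplus N$ forces $Q^*h=0$ and hence $h=0$. Thus $W^*\oplus N$ is a complement of $Y^\perp$, and $Y^*\simeq N\oplus W^*$. Since $N^{**}\simeq N\oplus W^*$ and $W$ is reflexive, induction gives
\[
 Y^{(2r-1)}\simeq N\oplus(W^*)^r,\qquad Y^{(2r)}\simeq N^*\oplus W^r\qquad(r\ge1).
\]
All these spaces are separable. The operators $P_n\oplus C_{1/n}^*\oplus\cdots\oplus C_{1/n}^*$ on $N\oplus(W^*)^r$ are compact, and their adjoints converge pointwise to the identity. Lemma~\ref{lem:metric} with $G=Y^{(2r-1)}$ shows that $Y^{(2r-1)}$ and $Y^{(2r)}$ have the MCAP.
\end{proof}

\section{A bidual without the CAP whose dual has the BCAP}\label{sec:james}
\subsection{A \texorpdfstring{$J$}{J}-sum which lifts the kernel}
The $J$-sum of \cite{Bel} represents a separable space as the space of limits of sequences of bounded square variation, with terms taken in increasing finite-dimensional subspaces. We need every vector of $E$ to give a constant sequence. For this reason we take the terms in finite-dimensional quotients of subspaces containing $E$.

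\begin{proposition}\label{prop:james}
There are a Banach space $Z$ with a shrinking FDD, a surjective operator $q:Z^{**}\to W$ with kernel $Z$, and an operator $j:E\to Z^{**}$ with $qj=\iota$, such that $Rq$ is the pointwise limit of a sequence of finite-rank operators.
\end{proposition}
\begin{proof}
Multiplying $R$ by a positive constant, we may assume that $\|R\|\le1$. Choose increasing finite-dimensional subspaces $W_n\subset W$ with dense union. Let $(g_i)$ be dense in $W^*$ and put $F_n=\operatorname{span}\{g_i,R^*g_i:i\le n\}$. The seminorms
\[
 p_n(w)=\max\Big\{\|Rw\|,\ \sup_{g\in F_n,\ \|g\|\le1}|g(w)|\Big\}
\]
increase to the norm of $W$. Let $G_n$ be the quotient of $E+W_n$ by the subspace on which $p_n$ vanishes. It is finite dimensional, because $F_n$ and $R(E+W_n)=R(W_n)$ are.

We write an element of $\prod_nG_n$ as $x=(w_n)$, with representatives $w_n\in E+W_n$. Put
\begin{equation}\label{eq:jnorm}
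 \|x\|^2=\sup_{n_1<\cdots<n_r}\Big(\sum_{i=1}^{r-1}p_{n_i}(w_{n_{i+1}}-w_{n_i})^2+p_{n_r}(w_{n_r})^2\Big),
\end{equation}
where the supremum runs over all finite chains of indices, including those of length one. The value does not depend on the representatives, since the seminorms increase. Let $X$ be the space of sequences for which it is finite. We have $p_n(w_n)\le\|x\|$, and the norm is lower semicontinuous for coordinatewise convergence. Hence $X$ is a Banach space. Let $Z$ be the closure in $X$ of the finitely supported sequences.

\smallskip\noindent\emph{The bidual of $Z$.}
Put $S_nx=(w_1,\ldots,w_n,0,0,\ldots)$. The number $\|S_nx\|^2$ is the supremum in \eqref{eq:jnorm} over the chains contained in $[1,n]$. So $\|S_nx\|$ increases to $\|x\|$, and $(G_n)$ is a monotone FDD of $Z$.

Suppose that $x=x^1+\cdots+x^s$, where $x^a$ is supported in $I_a$ and $I_1<\cdots<I_s$ are intervals which partition $\mathbb N$. Fix a chain. When $n_i$ and $n_{i+1}$ lie in different intervals, use
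\[
 p_{n_i}(w_{n_{i+1}}-w_{n_i})^2\le2p_{n_i}(w_{n_i})^2+2p_{n_{i+1}}(w_{n_{i+1}})^2 .
\]
The differences inside $I_a$, together with the term for the last index of the chain in $I_a$, then contribute at most $2\|x^a\|^2$. The term for the first index contributes at most $2\|x^a\|^2$. Therefore
\[
 \|x^1+\cdots+x^s\|^2\le4\sum_a\|x^a\|^2 .
\]
It follows that bounded block sequences in $Z$ are weakly null, so the FDD is shrinking. For a monotone shrinking FDD, the bidual is isometric to the space of sequences with $\sup_n\|S_nx\|<\infty$, and the canonical embedding becomes the inclusion. This is \cite[Proposition~1.b.2]{LT} for bases, and the proof for FDDs is the same. Thus $Z^{**}=X$.

\smallskip\noindent\emph{The limit map.}
Fix $x=(w_n)\in X$ and put
\[
 \tau_n^2=\sup_{n\le n_1<\cdots<n_r}\ \sum_{i=1}^{r-1}p_{n_i}(w_{n_{i+1}}-w_{n_i})^2 .
\]
These numbers decrease to zero. Otherwise, placing suitable chains one after another would make \eqref{eq:jnorm} infinite. In particular,
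\begin{equation}\label{eq:cauchy}
 p_n(w_m-w_n)\le\tau_n\longrightarrow0\qquad(m>n).
\end{equation}
For $g\in\bigcup_nF_n$ the limit $\lim_mg(w_m)$ therefore exists. It is independent of the representatives and has modulus at most $\|g\|\,\|x\|$. By density and reflexivity there is a unique $w\in W$ with $g(w)=\lim_mg(w_m)$ for all such $g$. The formula $qx=w$ defines a linear contraction.

By \eqref{eq:cauchy}, the sequence $(Rw_m)$ converges in norm. Since $R^*g_i\in F_i$, we have $g_i(Rw_m)\to g_i(Rw)$ for every $i$, so the limit is $Rw$. Thus the finite-rank contractions $x\mapsto Rw_m$ converge pointwise to $Rq$. Letting $m\to\infty$ in \eqref{eq:cauchy}, we also obtain
\begin{equation}\label{eq:near}
 p_n(qx-w_n)\le\tau_n .
\end{equation}

\smallskip\noindent\emph{The kernel, the range and the lifting.}
The map $q$ vanishes on finitely supported sequences, and hence on $Z$. Conversely, if $qx=0$, then $p_m(w_m)\le\tau_m$ for all $m$ by \eqref{eq:near}. Evaluate \eqref{eq:jnorm} for $x-S_nx$. The difference which crosses the index $n$, the sum of the later differences, and the final term are each at most $\tau_n^2$. So $\|x-S_nx\|\le\sqrt3\,\tau_n$, and $x\in Z$.

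For $w\in W_n$, the sequence $(0,\ldots,0,w,w,\ldots)$ with first nonzero term in place $n$ has norm at most $\sqrt2\,\|w\|$, and $q$ maps it to $w$. As $\bigcup_nW_n$ is dense, $q$ is onto. Finally, for $w\in E$ put $jw=(w,w,\ldots)$. Then $\|jw\|=\sup_np_n(w)=\|w\|$ and $qjw=w$.
\end{proof}

\subsection{The duals of \texorpdfstring{$X$}{X}}
\begin{proof}[Proof of Theorem~\ref{thm:bidual}]
Take $Z$ from Proposition~\ref{prop:james} and put $X=Z^{**}$. Then $X/Z\simeq W$, so $X$ is separable. By Lemma~\ref{lem:criterion}, $X$ fails the CAP.

The canonical decomposition $Z^{***}=Z^*\oplus Z^\perp$ gives $X^*\simeq Z^*\oplus W^*$. Taking duals repeatedly, we obtain
\[
 X^{(2r)}\simeq X\oplus W^r,\qquad X^{(2r+1)}\simeq Z^*\oplus(W^*)^{r+1}\qquad(r\ge0).
\]
These spaces are separable. Those of even order contain a complemented copy of $X$ and so fail the CAP. Those of odd order have the BCAP, because $Z^*$ has an FDD and $W^*$ has the MCAP. This proves (1) and (2).

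For (3), give $X$ any equivalent norm and suppose that $X^*$ has the MCAP. Then there is a net of compact contractions $T_\alpha$ on $X^*$ which converges pointwise to the identity. For $x\in B_X$ the vectors $T_\alpha^*x$ lie in $B_{X^{**}}$ and converge weak$^*$ to $x$.

Suppose that $x$ is a strongly exposed point of $B_X$, and let $\varepsilon>0$. There is a slice $\{y\in B_X:\Re g(y)>c\}$ which contains $x$ and lies within distance $\varepsilon$ of $x$. By Goldstine's theorem, each $\xi\in B_{X^{**}}$ with $\Re\xi(g)>c$ is in the weak$^*$ closure of this slice. Every such $\xi$ therefore satisfies $\|\xi-x\|\le\varepsilon$. Hence $T_\alpha^*x\to x$ in norm.

The space $X$ is isomorphic to a separable dual, so it has the Radon--Nikod\'ym property. By a theorem of Phelps, $B_X$ is the closed convex hull of its strongly exposed points; see \cite[Chapters~III and~VII]{DU}. Since the net is bounded, $T_\alpha^*x\to x$ in norm for all $x\in X$. There is also a bounded projection $P:X^{**}\to X$, again because $X$ is isomorphic to a dual. The compact operators $PT_\alpha^*|_X$ are uniformly bounded and converge pointwise to $I_X$. This contradicts the failure of the CAP.
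\end{proof}

\section{Renormings and higher duals}\label{sec:cor}
\subsection{A separable dual with the CAP and without the BCAP}
The next lemma adapts the renorming argument of Figiel and Johnson \cite{FJ} to compact operators which need not be adjoints.

\begin{lemma}\label{lem:renorm}
Let $X$ be a dual Banach space and let $\lambda\ge1$. If the dual of every equivalent norm on $X$ has the $\lambda$-BCAP, then $X$ has the BCAP.
\end{lemma}
\begin{proof}
Put $c=\lambda(1+8\lambda)$. We first show that for every finite-dimensional $G\subset X$ there is a compact operator $A$ on $X$ with
\begin{equation}\label{eq:half}
 \|A\|\le c,\qquad \|Ax-x\|\le\tfrac12\|x\|\quad(x\in G).
\end{equation}
Consider the equivalent norm $\|x\|_G=\|x\|+8\lambda\dist(x,G)$. It is induced by an embedding of $X$ into $X\oplus_1X/G$. Passing to the second adjoint of this embedding shows that the bidual norm on $X^{**}$ is given by the same formula.

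Choose a finite set $\Phi\subset B_{X^*}$ such that $\|x\|\le2\max_{g\in\Phi}|g(x)|$ for $x\in G$. By hypothesis there is a compact operator $T$ on $X^*$, of norm at most $\lambda$ for the norm dual to $\|\cdot\|_G$, with $\|Tg-g\|\le1/16$ for $g\in\Phi$. The compact operator $B=T^*|_X:X\to X^{**}$ satisfies $\|Bx\|_G\le\lambda\|x\|_G$. Hence $\|B\|\le c$, and $\dist(Bx,G)\le\|x\|/8$ for $x\in G$.

For $x\in G$ with $\|x\|=1$, write $Bx-x=y+\xi$, where $y\in G$ and $\|\xi\|\le1/8$. For $g\in\Phi$ we have
\[
 |g(y)|\le|(Tg-g)(x)|+\|\xi\|\le\tfrac3{16}.
\]
So $\|y\|\le3/8$ and $\|Bx-x\|\le1/2$. Composing $B$ with a contractive projection of $X^{**}$ onto the dual space $X$ gives \eqref{eq:half}.

Now fix a finite-dimensional $G_0\subset X$. We construct compact operators $S_n$ with
\[
 \|S_n\|\le2c+2,\qquad \|(I-S_n)|_{G_0}\|\le2^{-n},
\]
starting with $S_0=0$. Given $S_n$, choose a finite $(c+1)^{-1}$-net $F$ in $S_n(B_X)$. Apply \eqref{eq:half} to $G=\operatorname{span}F+(I-S_n)G_0$, and set $S_{n+1}=A+(I-A)S_n$. The choice of $F$ gives $\|(I-A)S_n\|\le\frac12\|S_n\|+1$, so $\|S_{n+1}\|\le2c+2$. The identity $I-S_{n+1}=(I-A)(I-S_n)$ gives the second estimate. Since $G_0$ was arbitrary, $X$ has the $(2c+2)$-BCAP.
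\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unbounded}]
Let $X$ be the space of Theorem~\ref{thm:bidual}. It is a dual space without the CAP. By Lemma~\ref{lem:renorm}, for each $n\ge1$ it has a renorming $X_n$ such that $X_n^*$ fails the $n$-BCAP. The space
\[
 \Big(\bigoplus_{n\ge1}X_n\Big)_{\ell_2}^*=\Big(\bigoplus_{n\ge1}X_n^*\Big)_{\ell_2}
\]
is separable, as are all its duals. It has the CAP, because each summand is isomorphic to $X^*$. If it had the $\lambda$-BCAP, so would every summand, since the coordinate projections are contractive. This is false for $n\ge\lambda$.
\end{proof}

\subsection{The orders at which the CAP can fail}
\begin{proof}[Proof of Corollary~\ref{cor:pattern}]
We saw before the statement that (2) implies (1). For the converse, write $\Sigma(U)$ for the set of $m\ge0$ such that $U^{(m)}$ fails the CAP. We first find spaces $U_r$, all of whose duals are separable, with
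\[
 \Sigma(U_0)=\{0\},\qquad \Sigma(U_r)=\{r,r+2,r+4,\ldots\}\quad(r\ge1).
\]
By Theorems~\ref{thm:dual} and~\ref{thm:bidual} we can take $U_0=Y$ and $U_1=Z^*$. Given $U_r$ with $r\ge1$, let $U_{r+1}$ be the space $N$ supplied by Theorem~\ref{thm:lind} for $U=U_r$. Both $N$ and $N^*$ have bases, and
\[
 N^{(m+2)}\simeq N^{(m)}\oplus U_r^{(m+1)}\qquad(m\ge0).
\]
Thus all duals of $N$ are separable. Moreover, $m+2\in\Sigma(N)$ exactly when $m\in\Sigma(N)$ or $m+1\in\Sigma(U_r)$. Induction on $m$ gives $\Sigma(N)=\{r+1,r+3,\ldots\}$.

Let $\Sigma$ satisfy (1). If $\Sigma$ is empty, take $U=\ell_2$. Otherwise let $U$ be the $\ell_2$ sum of the spaces $U_r$ with $r\in\Sigma$. Its $m$th dual is the $\ell_2$ sum of their $m$th duals. All these duals are separable, and
\[
 \Sigma(U)=\bigcup_{r\in\Sigma}\Sigma(U_r)=\Sigma .\qedhere
\]
\end{proof}

\end{document}
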